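# Extending Four-Dimensional Ricci Flow under a Scalar Curvature Integral Bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\{(M^n,g(t)),\ 0\le t<T<\infty\}$ be a closed Ricci flow. Bing Wang proved that it extends over $T$ if the Ricci curvature is bounded below and the scalar curvature lies in $L^{(n+2)/2}(M\times[0,T))$, and he asked whether the Ricci bound is needed. We show that it is not needed when $n=4$. The exponent is optimal. We also show that the scalar curvature of a singular four-dimensional flow blows up at least at the Type I rate along a sequence of times.

## 1. Is a Ricci lower bound needed to extend the flow?

A closed solution of $\partial_tg=-2Ric$ continues as long as its curvature tensor is bounded (Hamilton [Ha]), and even as long as its Ricci tensor is bounded (Sesum [Se]). Wang [Wa] weakened this to the two conditions
$$Ric\ge -A,\qquad \int_0^T\!\!\int_M|R|^{\frac{n+2}2}\,dv\,dt<\infty .$$
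He removed the first condition in dimension three and asked about higher dimensions. Di Matteo [DM] allowed mixed norms but kept the Ricci bound. Ma and Cheng [MC] traded it for an integral bound on the Weyl tensor. Scalar curvature criteria are also known under Type I assumptions [EMT, LeS, BD] and for Kähler flows [Zh].

In dimension four, Bamler and Zhang [BZ] and Simon [Si] showed that a flow with bounded $R$ converges to an orbifold. Liu and Simon [LiS] obtained an orbifold continuation when $R$ is bounded in $L^p(M)$ for some $p>2$. Recently, OpenAI [O2, O3] proved that a four-dimensional flow with **uniformly bounded** $R$ extends smoothly, and showed in [O1] that this fails in high dimensions. So Wang's question has a negative answer for large $n$. We answer it positively for $n=4$.

**Theorem 1.1.** *Let $\{(M^4,g(t)),\ 0\le t<T<\infty\}$ be a closed Ricci flow. If $R\in L^\alpha(M\times[0,T))$ for some $\alpha\ge3$, then the flow extends smoothly over $T$.*

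This follows from a scale invariant statement about the curvature radius $\rho$ (Definition 2.1).

**Theorem 1.2.** *If a closed four-dimensional Ricci flow does not extend over $T<\infty$, then there are points $(x_i,t_i)$ with*
$$\rho(x_i,t_i)\to0,\qquad \inf_i\ (\rho^2R)(x_i,t_i)>0 .$$

**Remark 1.1.** The case $\alpha=\infty$ of Theorem 1.1 is the main theorem of [O2]. Theorem 1.2 also gives $\limsup_{t\to T}(T-t)\max R>0$, and it upgrades the continuation in [LiS] to a smooth one. See Corollary 3.1.

We rely on Bamler's structure theory [Ba2] and on the elliptic inequality of the preprint [O3]. Both are quoted in Section 2 and are not reproved. The following ideas also appear in [O2]: attaching an ALE end to a cluster of bubbles, comparing its renormalized Einstein–Hilbert functional with $\iint|Ric|^2$, removing a critical mode by the Bianchi identity, and using a maximal function in time.

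The argument of [O2] starts from consequences of the pointwise scalar bound, such as $|Ric|\le C\rho^{-1}$, a bound for $\int|Rm|^2$, and control of distances. These are not available here. We use only scale invariant estimates, and we control the inner bubbles by induction on the order of the orbifold group.

**Organization.** Section 2 fixes notation and states the quoted results. Section 3 deduces Theorem 1.1 from Theorem 1.2. Section 4 describes necks and bubbles, Section 5 proves local parabolic estimates, and Section 6 constructs the ALE end. Theorem 1.2 is proved in Section 7.

## 2. Preliminary

Throughout, $M$ is closed, connected and four-dimensional, and constants may depend on the flow. Since $\partial_tR=\Delta R+2|Ric|^2$, the scalar curvature is bounded below. The letter $\Gamma$ denotes a nontrivial finite subgroup of $O(4)$ acting freely on $S^3$. Such a group fixes no nonzero vector. The Euclidean metric is $g_E$.

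**Definition 2.1.** For a tensor $U$ and a function $f$ of time, put
$$\rho(x,t)=\sup\{s\le1:\ |Rm(\cdot,t)|\le s^{-2}\text{ on }B_t(x,s)\},$$
$$|U|_k=\sum_{j\le k}\rho^j|\nabla^jU|,\qquad \mathcal M_hf(t)=\sup_{0<s\le h}\frac1s\int_{t-s}^t|f| .$$

The function $\rho$ is continuous, and $1$-Lipschitz in space. The operators $\mathcal M_h$ are bounded on $L^2$ and $L^\infty$ uniformly in $h$, and we often omit $h$.

In a Cartesian chart, $U=O(w)$ includes scaled Hölder bounds on derivatives up to a fixed large order. Our estimates on the flow hold for every order, and each construction loses boundedly many derivatives, so we do not count them.

**Example 2.1** ([Wa]). On the shrinking round $S^4$, we have $R=2/(T-t)$ and the volume is a multiple of $(T-t)^2$. Thus $R\in L^\alpha$ for all $\alpha<3$, and the exponent in Theorem 1.1 cannot be lowered.

Noncollapsing, forward and backward pseudolocality ([Pe], [Lu], [Ba2, Theorem 2.47]) and Shi's estimates give the following.

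**Theorem 2.1.** *There is $c\in(0,\frac14)$ such that, for $t\ge T/2$ and $\rho=\rho(x,t)$, we have $|\nabla^kRm|\le C_k\rho^{-2-k}$ on $B_t(x,c\rho)$ at all times $s<T$ with $|s-t|\le c\rho^2$. The ball $B_t(x,c\rho)$ is uniformly noncollapsed.*

On this cylinder $Ric$ solves a homogeneous linear parabolic system with controlled coefficients. Hence
$$\rho^2|Ric|_k(x,t)\le C_k\,\mathcal M_{c\rho^2}\big(\|Ric\|_{L^2(B_t(x,c\rho))}\big)(t).\tag{2.1}$$

**Theorem 2.2** (Bamler [Ba2, Section 2, especially Theorems 2.16, 2.37, 2.46]).

(a) *Let $\lambda_i\to0$ and $t_i\to T$. Equip the flows $\lambda_i^{-2}g(t_i+\lambda_i^2s)$ with conjugate heat kernel measures $\nu^i_s$ based at $(x_i,0)$. If $\iint|Ric|^2d\nu^i_s\,ds\to0$, then a subsequence $\mathbb F$-converges to the static flow on a complete Ricci-flat orbifold $X$ with isolated singularities. The metrics and measures converge smoothly on $X_{reg}\times(-\infty,0)$, and $X_{reg}$ has full limit measure.*

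(b) *If the flow does not extend over $T$, there is a conjugate heat flow $\nu_t$ of probability measures with the following property. For any $\lambda_i\to0$, the flows $\lambda_i^{-2}g(T+\lambda_i^2s)$ subconverge in the same sense to a gradient shrinking soliton with its soliton measure. The limit is an orbifold with isolated singularities, and is not $\mathbb R^4$.*

In (b), $\nu$ is a limit of kernels based at points where $|Rm|\to\infty$. Euclidean limits are then excluded by $\varepsilon$-regularity [Ba1, Theorem 10.2].

For a metric with one end, on which $g-g_E=O(|x|^{-q})$ with $q>1$, define
$$E(g)=\lim_{s\to\infty}\Big(\int_{|x|<s}R\,dv-\int_{|x|=s}(\partial_jg_{ij}-\partial_ig_{jj})n_i\,dS\Big),$$
where the first integral includes the compact part (see [DO] and [O3, Section 2]). This functional scales like length squared. It is invariant under rotations of the chart and under isotopies with displacement $O(|x|^{1-q})$. Its variation is
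$$DE_g(h)=\int\langle\tfrac12Rg-Ric,\ h\rangle\,dv.\tag{2.2}$$

Now fix a finite rooted tree of Ricci-flat four-manifolds $(V_v,h_v)$. Each consists of a compact core, one exterior end, and one punctured end for each child. The ends carry Cartesian charts modulo groups $\Gamma$, with the same group at both ends of an edge.

Take scales $a_v=a_{v,j}$ with $a_{\rm root}=1$ and $a_c/a_p\to0$ for each child $c$ of $p$. Join the corresponding ends by $x=a_px_p=a_cx_c$ at $|x|=\sqrt{a_pa_c}$. Fix $\beta>0$ and $q>1$, and set

- $\varrho=|x|$ and $w=(a_c/\varrho)^\beta+(\varrho/a_p)^\beta$ on each joining neck;
- $\varrho=|x|$ and $w=\varrho^{-q}$ on the exterior end of the root;
- $\varrho=a_v$ and $w=1$ on the core of $V_v$.

**Theorem 2.3** (OpenAI [O3, Theorem 2.2]). *Let $g_j$ be metrics on the joined manifolds with $a_v^{-2}g_j\to h_v$ on compact subsets of each $V_v$. Suppose that, uniformly in $j$,*

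1. *$g_j-g_E=O(w)$ on the necks and the root end, with $20$ scaled derivatives;*
2. *$\varrho^2Ric(g_j)=O(e_jw)$ everywhere, with $10$ scaled derivatives, where $e_j\to0$.*

*Then $E(g_j)=o(e_j)$.*

## 3. Proof of Theorem 1.1, assuming Theorem 1.2

Theorem 1.1 is the case $p=q=\alpha$ of the following statement.

**Corollary 3.1.** *Suppose a closed four-dimensional Ricci flow does not extend over $T<\infty$. Then*
$$\limsup_{t\to T}\,(T-t)\max_MR>0 .$$
*Moreover, $R\notin L^q([0,T);L^p(M))$ whenever $\frac2p+\frac1q\le1$ and $(p,q)\ne(2,\infty)$.*

*Proof.* Take the points of Theorem 1.2 and write $\rho_i=\rho(x_i,t_i)$. Necessarily $t_i\to T$. By Theorem 2.1, there is $a>0$ such that $R\ge a\rho_i^{-2}$ on a set of volume at least $a\rho_i^4$ at each time in $[t_i-a\rho_i^2,t_i]$.

At the left endpoint of this interval, $(T-t)\max R\ge a^2$. The mixed norm over the interval is at least a fixed multiple of $\rho_i^{4/p+2/q-2}$. If $q<\infty$, this does not tend to zero, although the intervals shrink to $T$. If $q=\infty$ and $p>2$, it tends to infinity. ∎

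## 4. Neck and bubble control

From now on we suppose that the conclusion of Theorem 1.2 fails. Since $R$ is bounded below, this means that
$$\rho^2R\to0\quad\text{uniformly as }\rho\to0.\tag{H}$$
To *blow up* at $(x_i,t_i)$ is to rescale and translate so that $\rho(x_i,t_i)=1$ and $t_i=0$. We pass to subsequences freely.

**Definition 4.1.** A *model* is a complete Ricci-flat four-orbifold $X\ne\mathbb R^4$ with finitely many singular points, whose blow-downs converge to a flat cone $\mathbb R^4/\Gamma_\infty$, smoothly away from the vertex. Define $\rho_X$ as in Definition 2.1, without the restriction $s\le1$, and with $|Rm|=\infty$ at singular points.

By Bishop–Gromov, $|\Gamma_p|\le|\Gamma_\infty|$ at each singular point $p$, and equality forces $X$ to be a flat cone. A flat model is a cone, and on it $\rho_X=|z|$. The metric $\rho_X^{-2}g_X$ is complete on $X_{reg}$.

**Lemma 4.1.** *If $\rho(x_i,t_i)\to0$, the blow-ups subconverge to the static flow on a model $X$, smoothly on compact subsets of $X_{reg}\times(-\infty,0]$. The points $x_i$ converge to a regular point, and $\rho\to\rho_X$. If $(T-t_i)/\rho(x_i,t_i)^2\to\infty$, the same holds up to time $c/2$. In particular,*
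$$\rho^2|Ric|_k\to0\quad\text{uniformly as }\rho\to0.\tag{4.1}$$

*Proof.* In the rescaled flows,
$$R(x_i,0)=\int R\,d\nu^i_s+2\int_s^0\!\!\int|Ric|^2d\nu^i_{s'}\,ds'.$$
The left side tends to zero by (H), and $R\ge-o(1)$. So Theorem 2.2(a) gives a limit $X$. By Theorem 2.1, the smooth convergence extends to time $0$.

Perelman's logarithmic Sobolev inequality passes to $X$ at all scales, so $X$ has Euclidean volume growth. Its tangent cones at infinity are therefore metric cones. By a diagonal argument they are again limits as in Theorem 2.2(a), so they are flat orbifold cones. Volume convergence and $\varepsilon$-regularity give smooth convergence away from the vertex. In particular, the singular set of $X$ is finite.

Clearly $\liminf\rho\ge\rho_X$. If $\limsup\rho>\rho_X$ somewhere, the curvature of the sequence stays bounded on balls of fixed size around points approaching a singular point of $X$. These noncollapsed balls would contain arbitrarily short loops with a definite amount of holonomy, which is impossible.

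For small $s>0$, the measure $\nu^i_{-s}$ puts most of its mass in $B_0(x_i,c)$. It also puts most of its mass in the image of a fixed compact subset of $X_{reg}$. So these two sets meet. Since $\rho\to\rho_X$, it follows that $x_i$ converges to a regular point with $\rho_X=1$. Thus $X\neq\mathbb R^4$.

For the forward statement, apply what we have proved at $(x_i,c/2)$. There $\rho$ is comparable to $1$, by Theorem 2.1. ∎

**Definition 4.2.** Fix a small $\epsilon_0$. A point $(x,t)$ is *conical* if, after scaling $\rho(x,t)$ to $1$, it lies on $\{|z|=1\}$ in an embedded annulus $\{\frac1{10}\le|z|\le10\}/\Gamma$ on which
$$\|g-g_E\|_{C^2}<\epsilon_0,\qquad \big|\rho-|z|\big|<\epsilon_0 .$$
A *neck* is a component of the set of conical points in a time slice. Its inner and outer radii are $r^-=\inf\rho$ and $r^+=\sup\rho$. The *depth* of a point of the neck is
$$D=\min\{\rho/r^-,\ r^+/\rho\}.$$
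At all other points put $D=1$.

Noncollapsing bounds $|\Gamma|$. For small $\epsilon_0$, overlapping charts differ by maps close to isometries of the cone. So the charts along a neck form a tube $S^3/\Gamma\times(\text{interval})$, along which $\rho$ is monotone up to a factor close to $1$. We call $|\Gamma|$ the *order* of the neck. Note that $D\to\infty$ implies $\rho\to0$.

**Lemma 4.2.** (a) *In Lemma 4.1, $X$ is a flat cone if and only if $D(x_i,t_i)\to\infty$.*

(b) *Suppose $D(x_i,t_i)\to\infty$. For large $i$, the cross-section through $x_i$ bounds a compact domain $\Omega_i$ on the side of decreasing $\rho$. Along a subsequence, $\Omega_i$ consists of the inner part of the given tube and a fixed finite tree of regions converging to nonflat models. The root has scale $r^-$. Each singular point of a vertex is joined to the end of a child by a neck. This neck has radii comparable to the scales of the two vertices, its ratio $r^+/r^-$ tends to infinity, and its order is smaller than that of the given neck.*

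*Proof.* (a) If $X$ is a cone, then $D\to\infty$ by Lemma 4.1. Conversely, if $D$ is unbounded, then $X$ contains a tube with $\rho_X\to0$ at one end and $\rho_X\to\infty$ at the other. The first end converges to a singular point $p$, and $|\Gamma_p|=|\Gamma|=|\Gamma_\infty|$. So $X$ is a cone. This argument also shows that the points of a tube which are far from both ends belong to the neck.

(b) Blow up at a point of the neck where $\rho\le2r^-$. By (a), the limit is a nonflat model. It contains the outgoing tube, so $|\Gamma_\infty|=|\Gamma|$, and its singular points have smaller order. Points approaching a singular point slowly enough have depth tending to infinity, and we repeat the construction with them. The orders decrease strictly, so the process stops.

The pieces define a local diffeomorphism into $M$ from a compact connected manifold, whose boundary maps to the given cross-section. Consider the set of points which share their image with another point. Comparing values of $\rho$ shows that it misses a collar of the boundary. It is therefore open and closed, hence empty. ∎

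**Definition 4.3.** Such a domain $\Omega$ is a *cap*, and its depth is the least depth on $\partial\Omega$. The neck through $\partial\Omega$ is the *root neck*. We write $r(t)$ for its inner radius and $\Omega'_t$ for its complement in $\Omega$. Put
$$m(t)=\sup_\Omega\ \min\{1,\rho^2/r(t)^2\}\,|Ric|(\cdot,t).$$

Arguing by contradiction with Lemma 4.2(b), we get constants $D_0,C_0$ such that every cap of depth at least $D_0$ satisfies
$$\rho\le C_0r(t)\ \text{ on }\Omega_t',\qquad\int_{\Omega'_t}D^{-1/4}\rho^{-4}\,dv\le C_0.\tag{4.2}$$
In addition, points of $\Omega'_t$ with $D\ge D_0$ lie on necks of smaller order than the root neck.

**Lemma 4.3.** *There is $\epsilon_1>0$ with the following property. Suppose that, at a length scale less than $\epsilon_1$, an embedded annulus $\{1\le|z|\le2\}/\Gamma$ satisfies $|g-g_E|\le\epsilon_1$ and $\rho\ge\frac1{10}$. Then $0.9\le\rho/|z|\le1.1$ on it.*

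*Proof.* Take counterexamples with $\epsilon_1\to0$. The function $\rho$ stays bounded on them, since the flat annulus does not embed isometrically in $\mathbb R^4$. So the annulus embeds isometrically in a model. By analyticity this model is flat, say $\mathbb R^4/\Gamma'$. The embedding lifts to a Euclidean motion conjugating $\Gamma$ into $\Gamma'$, and such a motion fixes the origin. Hence $\rho\to|z|$, a contradiction. ∎

**Lemma 4.4.** *After enlarging $D_0$ and $C_0$, there is $c_0>0$ with the following property. If $\Omega$ is a cap of depth at least $D_0$ throughout a compact time interval $I$, and $\int_Im\,dt\le c_0$, then $\sup_Ir\le C_0\inf_Ir$.*

*Proof.* Otherwise there is a sequence in which the depth and the ratio tend to infinity, while $\int m\to0$. Choose $s_i$ with $r(s_i)\ge\frac12\sup r$, scale so that $r(s_i)=1$, and let $X$ be the root model at time $s_i$. Remove from $X$ a distant end and small balls about the singular points. This leaves a compact set $Z$ whose boundary has wide collars, as close to flat annuli as we wish. Regard $Z$ as a subset of $\Omega_i$.

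Start at $s_i$ and move in either time direction. As long as $\rho\ge\rho_X/4$ on $Z$, we have $|Ric|\le C_Zm$ there, so $g(t)\to g_X$ uniformly on $Z$. On the collars, Lemma 4.3 gives $\rho\ge\rho_X/2$.

Any blow-up limit at such times contains an isometric copy of the interior of $Z$. For $y$ outside the collars, $B(y,0.9\rho_X(y))\subset Z$, so $\rho\ge\rho_X/2$ at these points too. By continuity, these bounds hold on all of $I$.

Consequently, a point of $Z$ where $Rm_X\ne0$ has $\rho$ comparable to $1$ and bounded depth at all times in $I$. By (4.2), $\inf_Ir$ stays away from zero. This is a contradiction. ∎

We also need the usual construction of coordinates on a neck (compare [BKN, Bn]).

**Lemma 4.5.** *Suppose the part $a\le\rho\le b$ of a neck is sufficiently deep and satisfies $\rho^2|Rm|_k\le w(\rho)$, where*
$$w(\rho)=\eta_1(a/\rho)^{1/4}+\eta_2(\rho/b)^{1/4}$$
*and $\eta_1,\eta_2$ are small. Then it carries a chart $\{2a\le|z|\le b/2\}/\Gamma$ in which $|z|/\rho$ is close to $1$ and $g-g_E=O(w)$.*

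*Proof.* Scale a dyadic piece to unit size and pass to its simply connected cover. Parallel transport on a fixed finite cover by balls, followed by patching, gives an orthonormal coframe with covariant derivative $O(w)$. Since $H^1=0$, this coframe equals $dz+O(w)$ for some chart $z$.

The deck transformations are then within $O(w)$ of Euclidean motions. Averaging over the finite group makes the action linear, and changes the chart by a translation and an error $O(w)$. Consecutive charts differ by $O(w)$ from a motion intertwining the two actions. This motion is orthogonal, because the actions fix only the origin. Rotate the charts successively and patch them with cutoff functions. ∎

## 5. Local parabolic estimates

Fix $(x,t)$ and $J>1$, and write $\rho=\rho(x,t)$. Let $B_J$ be the ball of radius $\log J$ about $x$ in the metric $\rho(\cdot,t)^{-2}g(t)$. On $B_J$, the function $\lambda=\rho(\cdot,t)/\rho$ lies in $[J^{-1},J]$. For a tensor $U$ on $P_J=B_J\times[t-J\rho^2,t]$, put
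$$[U]=\mathcal M_{J\rho^2}\Big(\sup_{B_J}|U|\Big)(t).$$
Given $J$, if $\rho$ is small, the curvature radius at each point of $B_J$ changes by a factor less than $2$ during this time interval. If $D(x,t)$ is large, each time slice of $P_J$ lies in a single neck. Both facts follow from Lemmas 4.1 and 4.2.

**Lemma 5.1.** *Given $\theta>0$ and $k$, there are $J,D_1,\rho_1$ with the following properties. If $D(x,t)\ge D_1$, then at $(x,t)$*
$$|U|_k\le\theta\Big[\frac{U}{\lambda^{-5/2}+\lambda^{-1/8}}\Big]\qquad\text{for }U=Ric\text{ and }U=Rm,\tag{5.1}$$
$$|\nabla Ric|_k\le\theta\Big[\frac{\nabla Ric}{\lambda^{-3/2}+\lambda^{-1/2}}\Big]+J\rho\,\sup_{P_J}|Rm|_{k+1}\cdot[Ric].\tag{5.2}$$
*If $\rho(x,t)\le\rho_1$, then*
$$|R|(x,t)\le\theta\,[\lambda^2Ric].\tag{5.3}$$

*Proof.* Take counterexamples with $J\to\infty$, and with $D\to\infty$ or $\rho\to0$ respectively. Blow up, and divide the tensor ($Ric$, $Rm$ or $\nabla Ric$) by the left side of the failed inequality. The quotient is locally bounded in $L^1_tL^\infty_x$.

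The tensors $Ric$ and $Rm$ solve homogeneous linear systems with locally bounded coefficients. The system for $\nabla Ric$ has the source $\nabla Rm*Ric$. After normalization this source tends to zero locally in $C^k$, by the factor $J$ in (5.2) and interior estimates for $Ric$.

Interior estimates now give a limit $u$ on $X_{reg}\times(-\infty,0]$ with
$$|u(\cdot,s)|\le n(s)\,\psi,\qquad\int_{-h}^0n\le h/\theta\quad\text{for all }h>0.$$
For (5.1) and (5.2), $X$ is a flat cone, $u\ne0$ solves the heat equation, and $\psi$ is the displayed denominator with $\lambda=|z|$. For (5.3), $u$ solves $\partial_su=\Delta_Lu$ on a model, $\operatorname{tr}u\neq0$, and $\psi=\rho_X^{-2}$. After mollifying in time, we may assume $n$ is locally bounded.

A function with such a bound vanishes if it solves the heat equation across the singular points. Indeed, $\psi\in L^1+L^p$ for some finite $p$, the heat semigroup maps this space to $L^\infty$ with norm tending to zero, and $n$ is bounded along a sequence $s\to-\infty$. So it suffices to remove the singularities. We work in uniformizing charts.

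In (5.2), the singularity $|z|^{-3/2}$ is weaker than the fundamental solution, so it is removable.

Suppose $u$ is a limit of Ricci tensors. Then $\mathcal Bu=0$ away from the singular point, where $\mathcal B=\operatorname{div}-\frac12d\operatorname{tr}$. Since $|u|\le C|z|^{-5/2}$ and $\frac52<3$, cutting off at small radii shows that, as distributions,
$$\mathcal Bu=0,\qquad(\partial_s-\Delta_L)u=A(s)\delta_0$$
for a symmetric tensor $A(s)$. On a Ricci-flat space, $\mathcal B\Delta_L=\Delta\mathcal B$. Hence $\mathcal B(A\delta_0)=0$. This gives $A=\frac12(\operatorname{tr}A)g$, so $A=0$. This proves (5.3), and (5.1) for $Ric$.

Finally, suppose $u$ is a limit of curvature tensors. Its Ricci contraction vanishes by the previous case. By the second Bianchi identity, the two-forms $u_{\cdot\cdot kl}$ are closed and coclosed on $\mathbb R^4\setminus\{0\}$. Since $\frac52<3$, they remain so across the origin. They are harmonic and decay at infinity, so they vanish. ∎

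## 6. Attaching an ALE end

All objects in this section are $\Gamma$-equivariant, and $\langle z\rangle=1+|z|$. For nonintegral $\beta>-2$, the Euclidean Laplacian has a bounded right inverse $G_\beta$ from $O(\langle z\rangle^{\beta-2})$ to $O(\langle z\rangle^\beta)$. By extension of the source, this also holds uniformly on large balls. We fix $\eta>0$ small enough for the two lemmas below. The implied constants do not depend on $S$, $\delta$, $\mu$ or $\eta$.

**Definition 6.1.** Let $g$ be a metric on a compact domain with boundary collar $\{1\le|z|\le4\}/\Gamma$. A *completion of error $\mu$* is an extension $\tilde g$ of $g$ over $\{|z|\ge4\}/\Gamma$ such that
$$\tilde g-g_E=O(\eta|z|^{-3/2}),\qquad Ric(\tilde g)=O(\mu|z|^{-7/2})\qquad\text{for }|z|\ge1 .$$

In the next lemma it is essential that no power or logarithm of $S$ is lost.

**Lemma 6.1.** *Let $\sigma=\frac18$, $S\ge\eta^{-1}$, $\eta S^{-\sigma}\le\delta\le\eta$ and $\mu\le\eta^3$. Put*
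$$w=\langle z\rangle^{-\sigma}+(\langle z\rangle/S)^\sigma,\qquad w_*=\eta\langle z\rangle^{-\sigma}+\delta(\langle z\rangle/S)^\sigma .$$
*Suppose $g$ extends to $\{1\le|z|\le S\}/\Gamma$ with*
$$g-g_E=O(w_*),\qquad Ric=O(\mu),\qquad |z|\nabla Ric=O(\mu w).$$
*Then $g$ has a completion of error $\mu+\delta S^{-2}$.*

*Proof.* If $\mu S^2>\eta$, replace $(S,\delta)$ by $(\sqrt{\eta/\mu},\eta)$. Otherwise replace $\delta$ by $\max\{\delta,\mu S^2\}$. So we may assume $\mu S^2\le\delta$.

*Step 1: a linear estimate.* Suppose $\Delta u=Pu+f$ on $B_{S/2}$, where
$$P=O(\eta'w)\big(\partial^2+\langle z\rangle^{-1}\partial+\langle z\rangle^{-2}\big),\qquad f=f_0+O(\mu w).$$
Here $\eta'$ is small and $f_0=O(\mu)$ is constant. Put $\Lambda=\mu S^2+\sup_{S/8\le|z|\le S/2}|u|$. Let $j\in\{0,1,2\}$, and suppose the Taylor terms of $u$ at $0$ of degree less than $j$ vanish. We claim that on $B_{S/4}$
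$$u=O\big(\Lambda(\langle z\rangle/S)^j\big).\tag{6.1}$$
If $j\le1$ and $u_j$ is the Taylor term of degree $j$, we also claim
$$|u-u_j|\le C\Lambda\,(\eta'+\langle z\rangle/S)\,(\langle z\rangle/S)^j.\tag{6.2}$$

Let $N$ be the norm of $u$ on $B_{S/4}$ with weight $(\langle z\rangle/S)^j$. Split $Pu$ at $|z|=\sqrt S$ and apply $G_{j-\sigma}$ and $G_{j+\sigma}$ to the two parts. This gives $v=O(\eta'N(\langle z\rangle/S)^j)$ with $\Delta v=Pu$. In the same way, using $f_0|z|^2/8$ for the constant part, we get $v'=O(\mu\langle z\rangle^2)$ with $\Delta v'=f$ and vanishing $1$-jet at $0$.

The function $H=u-v-v'$ is harmonic, and is bounded by $C(\Lambda+\eta'N)$. Its Taylor coefficients of degree less than $j$ are those of $-v$, so they are $O(\eta'NS^{-j})$. Taylor's theorem for $H$, with Schauder estimates for $u$ near $|z|=S/4$, gives $N\le C\Lambda+C\eta'N$. This proves (6.1). Subtracting the Taylor polynomials of degree $j$ from $H$ and $v$ gives (6.2).

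*Step 2: a family of harmonic charts.* Cut off $g-g_E$ in $1\le|z|\le2$ to obtain a metric $\hat g$ on the ball $B_S$. Let $A$ be an invariant constant symmetric tensor, and let $B$ be an invariant symmetric tensor depending linearly on $z$. Assume $|A|,|B|\le L\delta$, where the absolute constant $L$ is chosen below.

There is an equivariant polynomial map $p$ of degree at most two, depending linearly on $(A,B)$, with
$$\partial p+\partial p^T=A+B(z)/S .$$
Indeed, the symmetrized gradient is injective on homogeneous quadratic maps, hence bijective onto linear symmetric tensors by a dimension count. The vector $\Delta p$ is constant and invariant, so it is zero.

Using $G_{1\pm\sigma}$ and a Neumann series, we obtain $\hat g$-harmonic coordinates
$$y=z+p+O(\langle z\rangle w_*)$$
which depend continuously on $(A,B)$. Let $\gamma$ be the matrix of $\hat g$ in these coordinates. Then
$$\gamma=g_E-A-B(z)/S+O(w_*+L^2\delta^2),\qquad\partial\gamma=O(L\eta w/\langle z\rangle).$$

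Write $Ric(\gamma)=Q(\gamma)+\frac12\mathcal L_{V(\gamma)}\gamma$, where $V^k=\gamma^{ab}\Gamma^k_{ab}$. The operator $Q(\gamma)$ equals $-\frac12\gamma^{ab}\partial_a\partial_b\gamma$ plus terms quadratic in $\partial\gamma$. In our harmonic coordinates $V(\gamma)=0$.

Let $\chi$ equal $1$ for $|y|\le3$ and $0$ for $|y|\ge4$. By contraction with $G_{-3/2}$, the equation
$$Q(\gamma')=\chi Ric(\gamma)$$
has a solution $\gamma'=g_E+O(\eta\langle y\rangle^{-3/2})$ on $\mathbb R^4$, continuous in $(A,B)$.

Regard the components of $u=\gamma-\gamma'$ as functions of $z$. Since $\gamma^{ab}\partial_a\partial_b=\Delta_{\hat g}$ on functions, $u$ solves a system as in Step 1, with $\eta'=L\eta$ and $f=-2(1-\chi)Ric(\gamma)$. We have $\partial f=O(\mu w/\langle z\rangle)$, and integration from $|z|=\sqrt S$ shows that $f$ has the required form. Also $\Lambda\le CL\delta$.

*Step 3: choice of the chart.* Apply (6.2) on the sphere $|z|=\vartheta S$. With $j=0$ we get $|u(0)+A|\le\kappa$, where
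$$\kappa=C(L\eta+\vartheta)L\delta+C\vartheta^{-1}(\vartheta^{-\sigma}\delta+L^2\delta^2).$$
If $u(0)=0$, we may use $j=1$ and take odd parts to get $|S\partial u(0)+B|\le\kappa$. Choose $\vartheta$ small, then $L$ large, then $\eta$ small, so that $\kappa\le L\delta/2$.

Consider the map $(A,B)\mapsto(u(0),S\partial u(0))$ on the product of the two balls of radius $L\delta$. Deform its second component linearly to $-B$, and then its first component to $-A$. By the two estimates, no zero occurs on the boundary during this homotopy. So the map has nonzero degree and vanishes somewhere. For that choice of $(A,B)$, (6.1) gives
$$u=O(\mu'\langle z\rangle^2),\qquad\mu'=\delta S^{-2}.$$

*Step 4: the gauge term.* Let $V=V(\gamma')$, which is $O(\eta\langle y\rangle^{-5/2})$. Step 3 gives $V=O(\mu')$ on $|y|\le10$. On $|y|\ge4$, the Bianchi identity gives $\Delta_{\gamma'}V+Ric(V)=0$.

The integral of the Euclidean Laplacian $\Delta V$ is an invariant vector, so it is zero. The Newton potential maps sources $O(\langle y\rangle^{-9/2})$ of integral zero boundedly into $O(\langle y\rangle^{-5/2})$. In the latter norm we therefore have $\|V\|\le C\mu'+C\eta\|V\|$. Hence
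$$Ric(\gamma')=O(\mu'|y|^{-7/2})\qquad\text{for }|y|\ge3 .$$

Extend $y|_{B_{10}}$ to a diffeomorphism of $\mathbb R^4$ which is $O(\eta)$-close to the identity and equals it outside $B_{20}$. The pullback of $\gamma'$ differs from $g$ by $O(\mu')$ on $4\le|z|\le5$. Interpolating there gives the completion. ∎

**Lemma 6.2.** *Two completions of the same metric, both of small error $\mu$, satisfy $|E(\tilde g_1)-E(\tilde g_2)|\le C\mu^2$.*

*Proof.* Use the cutoff of Step 2 to turn both ends into metrics on $\mathbb R^4$ that agree on $B_4$. Take harmonic coordinates $y_j=z+O(\eta\langle z\rangle^{-1/2})$, and let $\gamma_j=g_E+O(\eta\langle y\rangle^{-3/2})$ be the resulting matrices. The map $\phi=y_2\circ y_1^{-1}$ fixes $0$ and is an isometry from $\gamma_1$ to $\gamma_2$ on $B_{3.9}$. Rotate $y_2$ so that $d\phi(0)$ is symmetric and positive.

Let $d$ be the $C^{2,1/2}$ norm of $\gamma_1-\gamma_2$ with weight $\langle y\rangle^{-3/2}$. Then $|d\phi(0)-\mathrm{id}|\le Cd$. Integrating the transformation law of the Christoffel symbols gives $\|\phi-\mathrm{id}\|_{C^{3,1/2}(B_{3.8})}\le Cd$.

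Thus $Ric(\gamma_1)-Ric(\gamma_2)$ is $O(\eta d)$ on $B_{3.8}$, and it is $O(\mu\langle y\rangle^{-7/2})$ outside $B_3$. Since $Ric=Q$ for both metrics, $d\le C\eta d+C\mu$. Hence $d\le C\mu$.

Cut off $\phi-\mathrm{id}$ between radii $3.5$ and $3.8$ to obtain a diffeomorphism $\Phi$, and put $\Psi=y_2^{-1}\Phi y_1$. This map is the identity on $B_3$. At infinity it differs from a small rotation by $O(|z|^{-1/2})$, so it preserves $E$. Moreover, $\Psi^*\tilde g_2-\tilde g_1$ is $O(\mu|z|^{-3/2})$ in weighted $C^2$ and is supported in $|z|\ge3$. Along the segment joining these two metrics, the integrand in (2.2) is at most $C\mu^2|z|^{-5}$, which is integrable. ∎

## 7. Proof of Theorem 1.2

Suppose $D(x_i,t_i)\to\infty$ and blow up at these points. Let $\Omega_i$ be the cap bounded by the cross-section through $x_i$. By Lemmas 4.1 and 4.2, $\Omega_i$ is a cap of depth tending to infinity, with $r_i(t)\to0$, uniformly on compact subsets of $(-\infty,0]$.

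**Proposition 7.1.** *In this situation, $\int_Im_i^2\,dt\to0$ for every compact interval $I\subset(-\infty,0)$.*

We use induction on the order $N$ of the root neck. Assume the proposition for all orders less than $N$. This assumption is vacuous when $N=2$.

**Lemma 7.1.** *There is $C_1$ such that for each $J$ there is $D_J$ with the following property. If $(x,t)$ lies on a neck of order less than $N$, and both $D(x,t)$ and $(T-t)/\rho(x,t)^2$ exceed $D_J$, then*
$$D(x,t)\le C_1D(x,s)\qquad\text{for }t-J\rho(x,t)^2\le s\le t .$$

*Proof.* Fix $J$, and consider a sequence for which both quantities tend to infinity. Blow up, and move the base point to time $c/2$ using Lemma 4.1. The induction hypothesis gives $\int_{-J}^0m\to0$. By Lemma 4.4, the inner radius of the neck through $x$ at time $s$ is at most $C_0$ times its value at time $t$.

For the outer radius, Lemmas 4.1 and 4.2 give a constant $D_2$, independent of $J$, such that a point $(y,t)$ of depth at least $D_2$ stays conical during $[t-\rho(y,t)^2,t]$, with nearly constant curvature radius. This covers the points of our neck with $\sqrt J\le\rho\le r^+/D_2$. The points with $1\le\rho\le\sqrt J$ stay conical during $[-J,0]$, by convergence to the cone. So the outer radius at time $s$ is at least $r^+/(2D_2)$. We may take $C_1=8\max\{C_0,D_2\}$. ∎

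**Lemma 7.2.** *Proposition 7.1 holds for order $N$, provided $\int m_i^2\,dt$ is bounded on every compact subinterval of $(-\infty,0)$.*

*Proof.* We omit the index $i$. Given $I$, fix a compact interval $I_0\subset(-\infty,0)$ which extends past $I$ on the right, and by twenty units on the left. Each estimate below may shorten the interval by one unit on the left, and $t_0$ denotes its current left endpoint.

Put $\varepsilon=\inf_{I_0}r$, so that $\varepsilon\to0$. Subdividing $I_0$ and using Lemma 4.4, we get $\varepsilon\le r(t)\le C\varepsilon$. The letter $f$ denotes functions $f(t)\ge1+m(t)$ whose $L^2$ norms are bounded independently of $i$.

*Step 1: the inner necks.* We claim that on $\Omega'_t$
$$\rho^2|Rm|_k\le CD^{-1/4},\qquad\rho^2|Ric|_k\le\varepsilon^2f(t)\,D^{-1/4}.\tag{7.1}$$
Define
$$W=\min\big\{D,\ \max\{1,\sqrt{t-t_0}/\rho\}\big\},\qquad F(t)=\sup_{\Omega'_t}W^{1/4}\rho^2|Ric|_k,$$
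and extend $F$ by zero for $t<t_0$. Given $\theta$, take $J$ from Lemma 5.1, and then take $L$ large.

Suppose $W(x,t)\ge L$. The slices of $P_J$ then lie on necks of order less than $N$, hence in $\Omega'_s$. By Lemma 7.1,
$$W\ge C^{-1}\min\{\lambda,\lambda^{-1}\}\,W(x,t)\quad\text{on }P_J,$$
with $C$ independent of $J$. So (5.1) gives $W^{1/4}\rho^2|Ric|_k\le C\theta\mathcal MF$ at $(x,t)$. If $W(x,t)<L$, we use (2.1) instead. Together these give
$$F\le C\theta\,\mathcal MF+C_L\,\varepsilon^2\mathcal Mm .$$

For each $i$, the function $F$ is bounded. So for small $\theta$ we can absorb the first term in $L^2$ and obtain $\|F\|_{L^2}\le C\varepsilon^2$. For $t\ge t_0+1$ we have $W=D$, since $D\le C\varepsilon/\rho$ on $\Omega'_t$. This proves the Ricci estimate. The same argument in $L^\infty$, with Theorem 2.1 in place of (2.1), proves the curvature estimate.

*Step 2: the root neck.* Put
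$$\delta=\varepsilon^{1/8}+\sup_{\Omega\times I_0}\rho^3|Rm|_{k+3},$$
$$w=(\varepsilon/\rho)^{1/4}+\delta\rho^{1/4},\qquad v=(\varepsilon/\rho)^{9/4}+\delta^{1/2}(\varepsilon/\rho)^{1/8}.$$
By Theorem 2.1 and convergence to the cone, $\delta\to0$. We claim that on $\Omega\cap\{\rho\ge\varepsilon\}$
$$\rho^2|Rm|_{k+1}\le Cw,\tag{7.2}$$
$$|Ric|_k\le f(t)\big((\varepsilon/\rho)^{9/4}+\delta^{1/2}\big),\qquad\rho|\nabla Ric|_k\le f(t)\big(v+\delta\rho^{1/4}\big).\tag{7.3}$$

Let $\varphi=(t-t_0)^2$, and again choose $\theta$, $J$, $L$ in this order. There are three kinds of points.

- If $\rho\le L\varepsilon$, then $\rho^2|Rm|_{k+1}\le C$ and $|Ric|_{k+1}\le C\mathcal Mm$.
- If $\rho\ge1/(4J)$ or $t-t_0\le2J\rho^2$, then $\varphi\le C_J\rho^4$. Hence $\varphi|Rm|_{k+3}\le C_J\delta\rho$.
- At every other point Lemma 5.1 applies. The cylinder $P_J$ lies in $\Omega\cap\{\rho\ge\varepsilon\}$, and $\varphi$ varies on it by a factor at most $4$.

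First let $F_1(t)=\sup\varphi\rho^2|Rm|_{k+1}/w$. By (5.1), $F_1\le C\theta\mathcal MF_1+C'$. Here and below, $C$ is independent of $\theta,J,L$, while $C'$ may depend on them. Absorbing in $L^\infty$ gives (7.2).

Next let $F_2(t)=\sup\varphi\rho|\nabla Ric|_k/w$. By (5.2) and (7.2),
$$F_2\le C\theta\mathcal MF_2+C'(1+\mathcal Mm).$$
Absorbing in $L^2$ gives $\rho|\nabla Ric|_k\le fw$. Integrate this along the root neck from $\partial\Omega$, where $|Ric|\le C\delta$. We get
$$|Ric|_{k+1}\le f\big((\varepsilon/\rho)^{1/4}+\delta\big).\tag{7.4}$$

Finally, let $F_3(t)$ be the supremum of $\varphi|Ric|_{k+1}/v$ over $\varepsilon\le\rho\le\delta^{-4}\varepsilon$. In this range $v\ge\delta$. Where $\rho\ge\delta^{-4}\varepsilon/(4J)$, we use (7.4). Elsewhere we use the three cases above, together with
$$v(\lambda\rho)\le(\lambda^{-5/2}+\lambda^{-1/8})\,v(\rho).$$
This gives $F_3\le C\theta\mathcal MF_3+C'(f+\mathcal Mm)$, which proves (7.3) in this range. For $\rho\ge\delta^{-4}\varepsilon$ we have $(\varepsilon/\rho)^{1/8}\le\delta^{1/2}$, so (7.3) follows from (7.4) and the bound on $F_2$.

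*Step 3: a fixed collar.* Let $K$ be large and fixed, and put $b=K\varepsilon$. From now on $i$ is large depending on $K$, but $C$ and $f$ do not depend on $K$. Put $\mu(t)=K^{-9/4}f(t)$. By (7.3), on $\Omega\cap\{\rho\ge b/32\}$,
$$|Ric|_k\le C\mu,\qquad\rho|\nabla Ric|_k\le C\mu\big((b/\rho)^{1/8}+\rho^{1/8}\big).\tag{7.5}$$

Measure lengths in units of $b$, and put $S=1/(2b)$. At each time, (7.2) and Lemma 4.5 give a chart $\{\frac18\le|z|\le S\}/\Gamma$ on the root neck with
$$g-g_E=O\big(K^{-1/4}|z|^{-1/4}+\delta(|z|/S)^{1/4}\big).$$

Fix the collar $\frac18\le|z|\le64$ of the chart at one time. As long as $\rho\ge|z|/4$ there, (7.5) shows that the metric changes by $O(\int\mu\,dt)=O(K^{-9/4})$. Lemma 4.3 then improves the bound on $\rho$, so this holds on the whole interval.

On this collar, the charts at other times therefore differ from the fixed one by an orthogonal map, up to an error $O(\eta)$. After rotating and patching, we may assume that they all agree on $1\le|z|\le8$. Let $\Omega^b\subset\Omega$ be the fixed domain bounded by $|z|=4$.

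By Lemma 6.1, $(\Omega^b,g(t))$ has a completion of error $b^2\mu(t)$ whenever $b^2\mu(t)\le\eta^3$. The other error term in that lemma is $o(b^2)$, and it is absorbed because $\mu\ge K^{-9/4}$. We now return to the original units, in which $E$ carries a factor $b^2$.

*Step 4: the scalar curvature is negligible.* Let $\omega(t)=\sup_{\Omega^b}\rho^2|R|$. Fix any $\theta>0$, and take $J$ from (5.3). For large $i$, the definition of $m$ and (7.3) give $\rho^2|Ric|\le C\varepsilon^2f$ wherever $\rho\le10Jb$, with $C$ independent of $J$. So $\omega\le C\theta\varepsilon^2\mathcal Mf$. As $\theta$ is arbitrary, $\|\omega\|_{L^2}=o(\varepsilon^2)$.

On $\Omega'_t$, (7.1) gives $R^2\le C\omega\,\varepsilon^2fD^{-1/4}\rho^{-4}$. On the rest of $\Omega^b$ we have $\int\rho^{-4}dv\le C_K$. By (4.2),
$$\iint_{\Omega^b}R^2\,dv\,dt=o(\varepsilon^4).\tag{7.6}$$

*Step 5: the energy inequality.* Divide the time interval into steps of length $b^2$. In the $n$th step, choose a time $s_n$ at which $f^2$ is at most its mean over that step. Then $b^2\mu(s_n)\le Cb\to0$, so $g(s_n)$ has a completion $\tilde g_n$. Put
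$$\zeta_n=b^2\mu(s_n)+b^2\mu(s_{n+1})+\int_{s_n}^{s_{n+1}}\mu\,dt .$$
By the Cauchy–Schwarz inequality, $\sum\zeta_n^2\le Cb^2\int\mu^2dt$.

Let $\chi$ equal $1$ on $\Omega^b$ and $0$ for $|z|\ge5$. For $s_n\le t\le s_{n+1}$, the metric
$$\tilde g_n+\chi\,\big(g(t)-g(s_n)\big)$$
is a completion of $g(t)$ of error $\zeta_n$. Apply (2.2) along this path, and compare its endpoint with $\tilde g_{n+1}$ by Lemma 6.2. We obtain
$$E(\tilde g_{n+1})-E(\tilde g_n)=\int_{s_n}^{s_{n+1}}\!\!\int_{\Omega^b}(2|Ric|^2-R^2)\,dv\,dt+O(b^2\zeta_n^2).\tag{7.7}$$
The errors sum to at most $Cb^4\int\mu^2dt\le CK^{-1/2}\varepsilon^4$.

Since $\|f\|_{L^2}\le C$, we can choose one time $s_n$ at least a unit before $I$, and one after $I$, at which $f\le C$. We check the hypotheses of Theorem 2.3 for the metrics $\varepsilon^{-2}\tilde g_n$ at either sequence of times.

- Lemma 4.2(b) gives a fixed tree along a subsequence.
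- On the joining necks, (7.1) and Lemma 4.5 give charts satisfying the metric bound with $\beta=\frac14$. On the completed end, the bound holds with $q=\frac32$.
- In the units of each vertex, these charts subconverge to charts on its ends. We adjust the embeddings of the cores on fixed collars to agree with them. The root vertex is the limit of the completed metrics.
- By (7.1), (7.3) and Definition 6.1, the Ricci bound holds with $e_j=C_K\varepsilon^2\to0$. In particular, the root vertex is Ricci-flat.

Hence $E(\varepsilon^{-2}\tilde g_n)=o(\varepsilon^2)$, that is, $E(\tilde g_n)=o(\varepsilon^4)$ at both times. Every subsequence has a further subsequence on which this holds, so it holds for the full sequence. Summing (7.7) between these times and using (7.6), we get
$$\limsup_{i\to\infty}\ \varepsilon^{-4}\iint_{\Omega^b}|Ric|^2\,dv\,dt\le CK^{-1/2}.$$

Finally, use (2.1) where $\rho\le b$ and (7.5) where $\rho\ge b$. This gives
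$$m\le C\varepsilon^{-2}\mathcal M_{b^2}\big(\|Ric\|_{L^2(\Omega^b)}\big)+C\mu .$$
So $\limsup_i\|m\|_{L^2(I)}\le CK^{-1/4}$. Letting $K\to\infty$ proves the lemma. ∎

*Proof of Proposition 7.1.* By Lemma 7.2, it remains to rule out $\int_Im_i^2\to\infty$ for some compact $I\subset(-\infty,0)$. Take an open interval $I'\supset I$ with compact closure in $(-\infty,0)$, and define
$$\ell_i(t)=\sup\Big\{\ell\le1:\ \ell\int_{t-\ell}^tm_i^2\le1\Big\}.$$
Then $\inf_I\ell_i\to0$. Choose $s_i\in I'$ at which $\operatorname{dist}(\cdot,\partial I')/\ell_i$ is at least half its supremum. This ratio tends to infinity, and $\ell_i(t)\ge\ell_i(s_i)/4$ whenever $|t-s_i|\le\frac12\operatorname{dist}(s_i,\partial I')$.

Rescale parabolically so that $s_i=0$ and $\ell_i(s_i)=1$. Now $\int m_i^2$ is bounded on compact subsets of $\mathbb R$, and $\int_{-1}^0m_i^2=1$. By Lemma 4.4, $r_i(t)$ is comparable to $r_i(0)$ on compact intervals. By (4.1), $m_i\le o(1)r_i^{-2}$. Hence $r_i\to0$.

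At time $1$, choose a point of the root neck with $\rho=1$. Its depth tends to infinity, and its neck has order $N$. On compact time intervals, the smaller cap it determines has the same function $r_i$. By (4.1), it has the same function $m_i$ up to $o(1)$. Lemma 7.2 now gives $\int_{-1}^0m_i^2\to0$, a contradiction. This completes the induction. ∎

*Proof of Theorem 1.2.* Suppose that the flow does not extend and that (H) holds. Take $\nu_t$ from Theorem 2.2(b). By (H), every limit soliton has $R=0$ on its regular part, and so $Ric=0$. A Ricci-flat shrinking soliton is a cone. So each limit is a flat cone $\mathbb R^4/\Gamma$, with the Gaussian measure centered at the vertex. As in Lemma 4.1, $\rho$ converges to $|z|$.

Consequently, for $t$ near $T$ there is a unique neck carrying more than half the mass of $\nu_t$. Let $r(t)>0$ be its inner radius. Convergence to the cone gives
$$\psi(\tau):=\frac{r(T-\tau)}{\sqrt\tau}\longrightarrow0\qquad\text{as }\tau\to0 .$$

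Put $\Lambda=4C_0^2$. Given any sequence $\tau_i\to0$, rescale about $T$ by the time scale $\tau_i$, and apply Proposition 7.1 at a point with $\rho=1$ on this neck at time $-\frac12$. We obtain $\int_{-\Lambda}^{-1}m_i\to0$. During $[-\Lambda,-1]$, the root neck is the one carrying most of $\nu$. By Lemma 4.4,
$$r(T-\tau)\ge C_0^{-1}r(T-\Lambda\tau)\qquad\text{for all small }\tau .$$
This says that $\psi(\tau)\ge2\psi(\Lambda\tau)$. Iterating, we contradict $\psi\to0$. ∎

**Remark 7.1.** Wang's Ricci lower bound is thus unnecessary for $n\le4$, while by [O1] it cannot be dropped in sufficiently high dimensions. Our proof does not treat the dimensions in between, where Ricci-flat cones need not be flat and their singularities need not be isolated. What is the first dimension in which $R\in L^{(n+2)/2}$ fails to guarantee extension?
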